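\documentclass{article}
\usepackage[text={6.2in,8.4in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\1{\mathbf 1}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}

\begin{document}
\title{On the pathwise nonuniqueness of nonnegative solutions\\ to stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonnegative solutions of
$$\partial_t u(t,x)=\tfrac12\partial_x^2u(t,x)+u(t,x)^\gamma\,\dot W(t,x),\qquad (t,x)\in\R_+\times\R,$$
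where $\dot W$ is space-time white noise and $0<\gamma<1/2$. We prove that (i) pathwise uniqueness fails for every nonzero, continuous, compactly supported initial function, and (ii) the probability that a solution charges a parabolic box is at most a constant multiple of its rescaled mean over a larger box. Earlier counterexamples for these exponents require an immigration term or solutions that change sign. The proof of (i) uses (ii) to show that the small components which break off the edge of the support amplify any perturbation of the noise.
\end{abstract}

\section{Introduction}

This paper concerns nonnegative solutions of the stochastic heat equation
\begin{equation}\label{SHE}
\begin{cases}
\partial_t u(t,x)=\frac12\partial_x^2u(t,x)+u(t,x)^\gamma\,\dot W(t,x),& (t,x)\in\R_+\times\R,\\
u(0,x)=u_0(x),& x\in\R,
\end{cases}
\end{equation}
where $\dot W$ is space-time white noise and $u_0\ge0$ is continuous with compact support. We ask whether two solutions with the same initial function and the same noise must coincide.

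Mytnik and Perkins \cite{MP} proved that they must when $3/4<\gamma\le1$, and Li, Xiong and Yang \cite{LXY} recently added $\gamma=3/4$. For $\gamma<3/4$, Mueller, Mytnik and Perkins \cite{MMP14} constructed nonzero solutions from $u_0=0$ with the coefficient $|u|^\gamma$. Those solutions change sign, so they leave the nonnegative problem open. For nonnegative solutions, Burdzy, Mueller and Perkins \cite{BMP} proved nonuniqueness for $\gamma<1/2$ after adding an immigration term $\psi(x)\ge0$, and Chen \cite{Chen} did the same for $\gamma=1/2$. Immigration is essential in both works, since it keeps creating mass inside the zero set. Without immigration, the case $\gamma=1/2$ is the equation of super-Brownian motion \cite{KS,Reimers}, for which nonuniqueness has just been proved in \cite{SBM}. The range treated in \cite{BMP} thus leaves the following question.
\begin{itemize}
\item Does pathwise uniqueness hold among nonnegative solutions of \eqref{SHE} when $0<\gamma<1/2$ and there is no immigration?
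\end{itemize}
For these exponents the branching property and the log-Laplace equation of super-Brownian motion are not available. What is known is that solutions have compact support, by Shiga \cite{Shiga} and Krylov \cite{Krylov}. Han, Kim and Yi \cite{HKY} extended Krylov's argument to general coefficients by splitting time according to the size of the solution; see also \cite{HKY2}. We use their idea to answer the question.

From now on $0<\gamma<1/2$, and
\[
a:=\frac1{2(1-\gamma)},\qquad \nu:=1+a\in\Big(\frac32,2\Big).
\]

\begin{theorem}[\bf Pathwise nonuniqueness]\label{thm:main}
Let $u_0$ be nonnegative, continuous, compactly supported and not identically zero. There is a filtered probability space carrying a white noise $W$ and two nonnegative solutions $u,v$ of \eqref{SHE}, both driven by $W$ and started from $u_0$, such that $\P(u\ne v)>0$.
\end{theorem}

The proof rests on a quantitative form of the compact support property. Write $S_t$ for the heat semigroup, $\|w\|$ for the $L^1$ norm, and $T_u:=\inf\{t:u(t,\cdot)\equiv0\}$.

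\begin{theorem}[\bf Local extinction and survival]\label{thm:ext}
There is $C=C(\gamma)$ such that every nonnegative solution of \eqref{SHE} has the following properties.
\begin{itemize}
\item[(i)] For $r>0$, $t\ge2r^2$ and $x\in\R$,
\[
\P\big(u\not\equiv0\text{ on }[t-r^2,t]\times[x-r,x+r]\big)\le \frac{C}{r^{2+\nu}}\int_{t-2r^2}^t\int_{x-2r}^{x+2r}S_{t'}u_0(y)\,dy\,dt'.
\]
\item[(ii)] For $t>0$, $\ C^{-1}\big(1\wedge\|u_0\|t^{-\nu/2}\big)\le\P(T_u>t)\le C\|u_0\|t^{-\nu/2}$.
\end{itemize}
\end{theorem}

\begin{remark}
The only nonnegative solution from $u_0=0$ is zero, so Theorem \ref{thm:main} covers every compactly supported initial function for which it could hold. Together with \cite{SBM}, it shows that pathwise uniqueness fails for \eqref{SHE} at every exponent in $(0,1/2]$. Our proof does not use \cite{SBM}, and it does not apply at $\gamma=1/2$, where $\nu=2$.
\end{remark}

\begin{remark}
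The proof of Theorem \ref{thm:main} is by contradiction. It does not decide whether solutions are unique in law, and it does not assume that they are.
\end{remark}

\subsection*{Proof ideas}

Theorem \ref{thm:ext} follows the scheme of \cite{Krylov,HKY}. A local mass is a nonnegative semimartingale, so its quadratic variation is controlled by the mass that flows in. Splitting according to the size of the solution turns this into a bound on the mass in a smaller region, and one iterates. In \cite{HKY} the large values are handled by a H\"older norm. We handle them by an $H^{-1}$ estimate and iterate over cylinders in the manner of De Giorgi. This makes the bound linear in the mean, which we need.

For Theorem \ref{thm:main} we assume uniqueness and compare solutions driven by noises with correlation $\rho<1$, as in the theory of noise sensitivity \cite{BKS,LJR}. Let $\delta$ be the smallest expected discrepancy between their extinction times, over initial pairs of unit mass. Uniqueness forces $\delta\to0$ as $\rho\to1$. However, in unit time the edge of the support releases about $\ell^{-2}$ isolated components of mass $\ell^\nu$. Each is a rescaled copy of the whole system. Up to small losses, it dies in one solution and survives in the other with probability at least $\delta$. If $\delta\gg\ell^2$, this is likely to happen to one of them, and the conditional expectation of the discrepancy then moves by about $\ell^\nu$. Hence $\delta\gg\ell^2$ implies $\delta\gtrsim\ell^\nu$. Since $\nu<2$, $\delta$ cannot be small. The view that the boundary of the zero set governs the separation of solutions is expressed in \cite{MMP17,HP}.

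Section \ref{sec:prelim} contains the definitions, and Section \ref{sec:ext} proves Theorem \ref{thm:ext}. Section \ref{sec:time} studies the extinction time under the assumption of uniqueness. Section \ref{sec:main} proves Theorem \ref{thm:main}.

\subsection*{Notation}

$C_c^+$ is the set of nonnegative continuous functions on $\R$ with compact support. We write $u_t=u(t,\cdot)$, $(f,g)=\int fg\,dy$, $w(I)=\int_Iw\,dy$ and $\bar w(y)=w([y,\infty))$. Primes on functions denote spatial derivatives. A \emph{weight} is a positive function $\psi$ with $|\log\psi(y)-\log\psi(z)|\le4|y-z|$. If $\psi$ is a weight, so is $S_t\psi$, and $C^{-1}\psi\le S_t\psi\le C\psi$ for $t\le1$. Constants $c,C>0$ may change from line to line and depend only on $\gamma$ unless stated otherwise.

\section{Preliminaries}\label{sec:prelim}

\begin{definition}
A \emph{solution} of \eqref{SHE} is a continuous adapted field $u\ge0$, with bounded support on bounded time intervals, such that for all $\phi\in C_c^\infty(\R)$,
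\[
(u_t,\phi)=(u_0,\phi)+\frac12\int_0^t(u_r,\phi'')\,dr+\int_0^t\!\!\int\phi(y)u(r,y)^\gamma\,W(dr\,dy).
\]
\emph{Pathwise uniqueness holds for} $w\in C_c^+$ if any two solutions started from $w$, on the same filtered space and with the same noise, are a.s.\ equal.
\end{definition}

For each $u_0\in C_c^+$ there is a nonnegative continuous weak solution of subexponential growth in space, and every such solution has bounded support on bounded time intervals \cite{Shiga,Krylov}. The support condition is therefore no restriction. We also use two standard facts.
\begin{itemize}
\item[(F1)] \emph{Yamada--Watanabe} \cite{Kurtz}. If pathwise uniqueness holds for $w$, the law of the solution is unique, and the solution is an adapted function of its noise. If $w$ is random and pathwise uniqueness holds for almost every value of $w$, the solution is a function of $w$ and the noise.
\item[(F2)] \emph{Selection and pasting.} Laws of solutions, and of pairs of solutions with a common noise, are described by countably many martingale conditions. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, such a law can be chosen as a universally measurable function of the initial value, also subject to a Borel constraint. The chosen law can be attached at a stopping time \cite[Section 6.1]{SV}. In particular, a solution defined up to a stopping time can be continued with the same noise, by sampling from the conditional law given the noise. So pathwise uniqueness also applies to solutions defined up to a stopping time.
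\end{itemize}

Our estimates must cover sums of solutions and solutions with killing.

\begin{definition}
A \emph{mass field} is a continuous adapted field $s\ge0$, with bounded support on bounded time intervals, such that for all $\phi\in C^{1,2}$,
\begin{equation}\label{field}
(s_t,\phi_t)=(s_0,\phi_0)+\int_0^t\big[(s_r,\partial_r\phi+\tfrac12\phi'')-(k_r,\phi_r)\big]dr+M_t(\phi).
\end{equation}
Here the $M(\phi)$ are continuous local martingales with $d\langle M(\phi),M(\psi)\rangle_t=(q_t,\phi_t\psi_t)\,dt$, and $q,k\ge0$ are predictable, locally bounded and zero off the support of $s$. The field is \emph{admissible} if $s^{2\gamma}\le q\le4s^{2\gamma}$, and \emph{conservative} if $k=0$.
\end{definition}

Solutions are conservative and admissible. So is $s=u+v$ when $u$ and $v$ are solutions driven by noises with correlation $\rho\in[0,1]$, because then $q=u^{2\gamma}+v^{2\gamma}+2\rho(uv)^\gamma$ and $2\gamma<1$.

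For a mass field and bounded measurable $\psi\ge0$, the process $(s_r,S_{t-r}\psi)$, $r\le t$, is a nonnegative local supermartingale. Hence
\begin{equation}\label{mean}
\E(s_t,\psi)\le(s_0,S_t\psi),
\end{equation}
and the zero function is absorbing. Since $2a(1-\gamma)=1$, the scaling
\begin{equation}\label{scale}
s^{(\ell)}(t,y):=\ell^{-a}s(\ell^2t,\ell y)
\end{equation}
preserves solutions and admissibility. It multiplies masses by $\ell^{-\nu}$. These classes are also preserved by reflection, by translation, and by restarting at a finite stopping time. Estimates stated for a deterministic initial value will be applied conditionally after stopping times.

\section{Local extinction and survival}\label{sec:ext}

\subsection{Estimates for the local mass}

\begin{lemma}\label{lem:energy}
Let $s$ be a mass field up to a bounded stopping time $\tau$. Let $\phi\in C^{1,2}$ take values in $[0,1]$ and vanish for large $|y|$. Put $Y_t=(s_t,\phi_t)$ and
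\[
\cI:=Y_0+\E\int_0^\tau\big(s_t,\ \phi+|\partial_t\phi|+|\phi'|+|\phi''|\big)\,dt .
\]
\begin{itemize}
\item[(i)] $\E Y_\tau+\E\int_0^\tau(k_t,\phi_t)\,dt\le\cI$.
\item[(ii)] If $Y\le\beta$ on $[0,\tau]$ for a constant $\beta$, then $\E\int_0^\tau(q_t+s_t^2,\phi_t^2)\,dt\le C\beta\cI$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{field}, localization and Fatou's lemma. It\^o's formula for $Y^2$ and (i) give
\begin{equation}\label{qv}
\E\int_0^\tau(q,\phi^2)\,dt\le\E Y_\tau^2+2\beta\,\E\int_0^\tau\big[(s,|\partial_t\phi|+|\phi''|)+(k,\phi)\big]dt\le5\beta\cI .
\end{equation}
The field $f=\phi s$ has drift $\frac12f''+(\partial_t\phi+\frac12\phi'')s-(\phi's)'-\phi k$. Let $K(y)=\frac12e^{-|y|}$, so that $K''=K-\delta_0$, and let $H=(f,K*f)\ge0$ be the squared $H^{-1}$ norm of $f$. By It\^o's formula, applied with $K$ mollified and then passing to the limit, the drift of $H$ is
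\[
H-(f,f)+2\big(K*f,(\partial_t\phi+\tfrac12\phi'')s-\phi k\big)+2(K'*f,\phi's)+\tfrac12(q,\phi^2).
\]
On $[0,\tau]$ we have $0\le K*f\le\beta/2$, $|K'*f|\le\beta/2$ and $H\le\beta Y/2$. Integrating, taking expectations and using \eqref{qv}, we get $\E\int_0^\tau(f,f)\,dt\le C\beta\cI$.
\end{proof}

In the next lemma we split time according to the size of the local mass.

\begin{lemma}\label{lem:var}
Let $s$ be a mass field with $q\le4s^{2\gamma}$, and let $\psi$ be a weight. Then
\begin{equation}\label{var}
\E\int_0^t(q_r,\psi)\,dr\le Ct^{\nu/2}(s_0,\psi)
\end{equation}
for $t\le1$, and for all $t>0$ if $\psi\equiv1$. If $s$ is also conservative, equality holds in \eqref{mean}, and $\|s_t\|$ is a martingale with variance at most $Ct^{\nu/2}\|s_0\|$.
\end{lemma}

\begin{proof}
By \eqref{scale} with $\ell=\sqrt t$, it suffices to treat $t=1$. Fix a smooth $\phi$ with $\1_{[-1,1]}\le\phi\le\1_{[-2,2]}$, and use the notation of Lemma \ref{lem:energy} with $\tau=1$. Let $F(y)=y^2$ on $[0,1]$ and $F(y)=2y-1$ for $y\ge1$. Then $F(y)\le2y$ and $F$ has slope in $[0,2]$. It\^o's formula for $F(Y)$ and Lemma \ref{lem:energy}(i) give
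\[
\E\int_0^1\1_{\{Y<1\}}(q,\phi^2)\,dt\le C\cI .
\]
When $Y\ge1$, we have $(q,\phi^2)\le4(1+s,\phi)\le20Y$. Therefore
\[
\E\int_0^1q_t([-1,1])\,dt\le Cs_0([-2,2])+C\,\E\int_0^1s_t([-2,2])\,dt .
\]
Translate this by $x$, multiply by $\psi(x)$, integrate in $x$ and use \eqref{mean}. This proves \eqref{var}. The last assertion follows because the local martingales involved have integrable brackets.
\end{proof}

\subsection{Proof of local extinction and survival: Theorem \ref{thm:ext}}

Let $Q=[0,2]\times[-2,2]$ and $Q^*=[1,2]\times[-1,1]$.

\begin{proposition}\label{prop:local}
Let $s$ be an admissible field up to a stopping time $\sigma$. Then
\[
\P\big(s\not\equiv0\text{ on }Q^*\cap\{t\le\sigma\}\big)\le C\,\E\iint_{Q\cap\{t\le\sigma\}}s .
\]
If $s_0=0$ on $[-2,2]$, the same bound holds with $[0,2]\times[-1,1]$ in place of $Q^*$.
\end{proposition}

\begin{proof}
Let $Q_j=[1-2^{-j},2]\times[-1-2^{-j},1+2^{-j}]$ for $j\ge0$. Choose cutoffs $\phi_j$ on $[0,2]\times\R$ that equal $1$ on $Q_{j+1}$, vanish outside $Q_j$ and at $t=0$, and satisfy $|\partial_t\phi_j|+|\phi_j'|+|\phi_j''|\le C4^j$. For the second assertion, use the time interval $[0,2]$ in every $Q_j$ and time-independent cutoffs. In both cases $Y^j=(s,\phi_j)$ starts from $0$. Define $\tau_{-1}=\sigma\wedge2$ and
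\[
\tau_j=\tau_{j-1}\wedge\inf\{t:Y^j_t\ge8^{-j}\},\qquad e_j=\E\iint_{Q_j\cap\{t\le\tau_{j-1}\}}s .
\]
Apply Lemma \ref{lem:energy} to $\phi_j$ and $\tau_j$, with $\beta=8^{-j}$ and $\cI\le C4^je_j$. Part (i) gives
\[
\P(\tau_j<\tau_{j-1})\le C\,32^je_j .
\]
Considering $s\le1$ and $s>1$ separately, we have $s\le s^{2\gamma}+s^2\le q+s^2$. Part (ii) therefore gives $e_{j+1}\le C2^{-j}e_j$. Thus $e_j\le C^j2^{-j(j-1)/2}e_0$, and
\[
\sum_{j\ge0}\P(\tau_j<\tau_{j-1})\le Ce_0 .
\]
If all $\tau_j$ equal $\tau_{-1}$, then $Y^j\le8^{-j}$ on $[0,\tau_{-1}]$ for every $j$. In that case $s$ vanishes on $\bigcap_jQ_j$ up to time $\tau_{-1}$.
\end{proof}

Since the bound is linear, it can be summed over boxes. Cover $\{2\}\times\R$ by translates of $Q^*$, use $\E[\|s_t\|;t\le\sigma]\le\|s_0\|$, and rescale. This gives
\begin{equation}\label{surv}
\P(s_t\ne0,\ t\le\sigma)\le C\|s_0\|t^{-\nu/2}.
\end{equation}
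Next let $s$ be admissible, let $L\ge2$, and suppose that $s_0$ is supported in $(-\infty,-L]$. Cover $[0,L]\times[0,\infty)$ by boxes, using the second assertion of Proposition \ref{prop:local} for $t\le2$. By \eqref{mean},
\begin{equation}\label{conf}
\P\big(s\not\equiv0\text{ on }[0,L]\times[0,\infty)\big)\le C\int_0^{L+1}\E\,\bar s_t(-1)\,dt\le C\|s_0\|e^{-L/4}.
\end{equation}
Rescaling \eqref{conf} shows that the probability that an end of the support advances by a fixed distance before time $\varepsilon$ tends to $0$ with $\varepsilon$. The convergence is uniform over admissible fields of a given initial mass.

\begin{proof}[\bf Proof of Theorem \ref{thm:ext}]
Part (i) follows from Proposition \ref{prop:local}, \eqref{scale} and \eqref{mean}. The upper bound in (ii) is \eqref{surv}. The lower bound follows from $\P(\|u_t\|>0)\ge(\E\|u_t\|)^2/\E\|u_t\|^2$ and Lemma \ref{lem:var}.
\end{proof}

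\subsection{Clearing an interval}

Let $s$ be conservative and admissible. Fix $0<t_0<t_1$, a compact interval $I$, and $\phi\in C_c^\infty(\R)$ with $0\le\phi\le1$ and $\phi=1$ near $I$. For $\lambda>0$ put
\[
\sigma=t_1\wedge\inf\{t:\langle M(\phi)\rangle_t=1\},\qquad
d\P_\lambda=\exp\big(-\lambda M_\sigma(\phi)-\tfrac12\lambda^2\langle M(\phi)\rangle_\sigma\big)\,d\P .
\]
By Girsanov's theorem, $s$ is admissible under $\P_\lambda$, with $k=\lambda\phi q\1_{\{t<\sigma\}}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{gir}
\P(A)\ge e^{-\lambda^2}\P_\lambda(A)^2\quad\text{for every event }A .
\end{equation}

\begin{lemma}\label{lem:clear}
For large $\lambda$, $\ \P_\lambda\big(s\not\equiv0\text{ on }[t_0,t_1]\times I\big)\le C\lambda^{-1/3}$. Here $C$ and the threshold for $\lambda$ depend only on $\gamma,t_0,t_1,I,\phi$ and an upper bound for $(s_0,e^{-4|\cdot|})$.
\end{lemma}

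\begin{proof}
By \eqref{mean}, the quantity $\cI$ of Lemma \ref{lem:energy}, computed under $\P_\lambda$, is bounded uniformly in $\lambda$ and in $\tau\le t_1$. Part (i) of that lemma gives $\lambda\E_\lambda\langle M(\phi)\rangle_\sigma\le C$. Hence
\[
\P_\lambda(\sigma<t_1)\le C/\lambda,\qquad \E_\lambda\int_0^\sigma(s^{2\gamma},\phi^2)\,dt\le C/\lambda .
\]
Let $\tau=\sigma\wedge\inf\{t:(s_t,\phi)\ge\lambda^{1/3}\}$. The same lemma gives
\[
\P_\lambda(\tau<\sigma)\le C\lambda^{-1/3},\qquad \E_\lambda\int_0^\tau(s^2,\phi^2)\,dt\le C\lambda^{1/3}.
\]
Splitting at the level $h=\lambda^{2/3}\ge1$, we have $s\le hs^{2\gamma}+s^2/h$. Therefore $\E_\lambda\int_0^\tau(s,\phi^2)\,dt\le C\lambda^{-1/3}$. Cover $[t_0,t_1]\times I$ by finitely many rescaled copies of $Q^*$ whose enlargements lie in $[0,t_1]\times\{\phi=1\}$, and apply Proposition \ref{prop:local} up to time $\tau$.
\end{proof}

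\section{The extinction time under pathwise uniqueness}\label{sec:time}

Let $\cU$ be the set of $w\in C_c^+$ for which pathwise uniqueness holds. It contains $0$, is universally measurable by (F2), and is invariant under translation and scaling. Theorem \ref{thm:main} says that $\cU=\{0\}$. \emph{In this section and in Section \ref{sec:proof} we assume that $\cU$ contains a nonzero function.}

\begin{lemma}\label{lem:U}
\begin{itemize}
\item[(i)] If $u$ is a solution with $u_0\in\cU$ and $\tau$ is a finite stopping time, then $u_\tau\in\cU$ a.s.
\item[(ii)] Let $w_1,w_2\in C_c^+$ have supports in $(-\infty,x)$ and $(x,\infty)$ respectively. If $w_1+w_2\in\cU$, then $w_1,w_2\in\cU$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Otherwise use (F2) to attach at time $\tau$ a pair of solutions with a common noise which, on $\{u_\tau\notin\cU\}$, differ with positive conditional probability. This contradicts $u_0\in\cU$.

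(ii) By symmetry it suffices to treat $w_1$. Suppose that $u,\tilde u$ start from $w_1$, are driven by $W$, and differ with positive probability. Let $z$ be a solution from $w_2$ with noise $Z$, with $(z,Z)$ independent of $(u,\tilde u,W)$. For small $\varepsilon$, \eqref{conf} shows that
\[
A_1=\{u\ne\tilde u,\text{ and both vanish on }[0,\varepsilon]\times[x,\infty)\}
\]
has positive probability. So does
\[
A_2=\{T_z\le\varepsilon,\text{ and }z\text{ vanishes on }[0,\varepsilon]\times(-\infty,x]\}.
\]
Indeed, take a compact interval $I\subset(x,\infty)$ with the support of $w_2$ in its interior, and define $\P_\lambda$ for $z$ with $t_0=\varepsilon/2$ and $t_1=\varepsilon$. For small $\varepsilon$, \eqref{conf} confines $z$ to $I$ until time $\varepsilon$ with $\P_\lambda$-probability at least $3/4$, uniformly in $\lambda$. Now apply Lemma \ref{lem:clear} and \eqref{gir}.

Let $\widehat W$ be the white noise equal to $Z$ on $\{t\le T_z,\ y>x\}$ and to $W$ elsewhere. Let $\sigma$ be the first time before $T_z$ at which $u$, $\tilde u$ or $z$ charges the opposite side of $x$, with $\sigma=\infty$ if there is no such time. Up to $\sigma$, both $u+z$ and $\tilde u+z$ solve \eqref{SHE} from $w_1+w_2$ with noise $\widehat W$, so they agree. But on $A_1\cap A_2$, which has positive probability, $\sigma=\infty$ and $u\ne\tilde u$.
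\end{proof}

Let $W$ and $W^\perp$ be independent white noises, and put $W^\rho=\rho W+\sqrt{1-\rho^2}\,W^\perp$ for $0\le\rho<1$. A \emph{$\rho$-pair} consists of solutions $u$ and $v$, started from elements of $\cU$ and driven by $W$ and $W^\rho$ respectively. With $\Phi(t)=e^{-(t\vee1)}$, define
\[
\delta(\rho):=\inf\big\{\E|\Phi(T_u)-\Phi(T_v)|:\ (u,v)\text{ is a $\rho$-pair with }\|u_0\|+\|v_0\|=1\big\}.
\]
Using \eqref{surv}, fix $b\ge1$ such that $\P(T_u\le b)\ge1/2$ for every solution with $\|u_0\|\le6$.

\begin{lemma}\label{lem:delta}
We have $\delta(\rho)>0$ for $\rho<1$, and $\delta(\rho)\to0$ as $\rho\uparrow1$.
\end{lemma}

\begin{proof}
By (F1), $\Phi(T_u)=F(W)$ and $\Phi(T_v)=G(W^\rho)$ for measurable $F,G$ with values in $[0,1]$. Let $F_n,G_n$ be their Wiener chaos components. The covariance of $F(W)$ and $G(W^\rho)$ is $\sum_{n\ge1}\rho^n\E[F_nG_n]$, so
\[
\E|F(W)-G(W^\rho)|\ge\E|F(W)-G(W^\rho)|^2\ge(1-\rho)(\operatorname{Var}F+\operatorname{Var}G).
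\]
One of the initial masses, say $\|u_0\|$, lies in $[1/2,1]$. Then $\P(T_u\le b)\ge1/2$, and $\P(T_u>2b)\ge c$ by Theorem \ref{thm:ext}(ii). Hence $\operatorname{Var}F\ge c$ and $\delta(\rho)\ge c(1-\rho)$.

By scaling, $\cU$ contains a function of mass $1/2$. Take it as both $u_0$ and $v_0$. Then $F=G$, and $\E|F(W)-F(W^\rho)|^2=2\sum_n(1-\rho^n)\E F_n^2\to0$.
\end{proof}

For $w\in\cU$ and $0\le t\le1$, let $\cV_t(w)=\E\,\Phi(t+T_u)$, where $u$ starts from $w$. Since $\Phi$ is constant on $[0,1]$, Lemma \ref{lem:U}(i) and (F1) show that for a solution with $u_0\in\cU$ and any stopping time $\sigma\le1$,
\begin{equation}\label{markov}
\E[\Phi(T_u)\mid\cF_\sigma]=\cV_\sigma(u_\sigma).
\end{equation}
The next lemma shows that added mass changes $\cV$ at least linearly. It uses a coupling with independent noise for the added mass, of a kind familiar from superprocesses (see, e.g., \cite{MT}).

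\begin{lemma}\label{lem:add}
There is $c_0>0$ with the following property. If $g\in C_c^+$, both $w$ and $w+g$ belong to $\cU$, and $\|w\|\le6$, then
\[
\cV_t(w)-\cV_t(w+g)\ge2c_0\,(\|g\|\wedge1)\qquad(0\le t\le1).
\]
\end{lemma}

\begin{proof}
Take a nonnegative weak solution, with $(u_0,z_0)=(w,g)$ and independent noises, of
\[
\partial_tu=\tfrac12u''+u^\gamma\dot W,\qquad
\partial_tz=\tfrac12z''+\big((u+z)^{2\gamma}-u^{2\gamma}\big)^{1/2}\dot W^\perp .
\]
The coefficients are continuous, grow sublinearly, and vanish when the corresponding component vanishes. So the construction by Lipschitz approximation and tightness in \cite[Theorem 2.6]{Shiga} applies to this system.

The sum $u+z$ has $q=(u+z)^{2\gamma}$, so it solves \eqref{SHE} from $w+g$ for a suitable white noise. The field $z$ is conservative with $q\le z^{2\gamma}$. By Lemma \ref{lem:var}, $Y=\|z_{3b}\|$ satisfies $\E Y^2\le\|g\|^2+C\|g\|$.

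By (F1) and It\^o's representation theorem, $\1_{\{T_u\le b\}}$ is a constant plus a stochastic integral against $W$. On the other hand, $Y-\|g\|$ is a stochastic integral against $W^\perp$. Hence
\[
\E[Y;T_u\le b]=\|g\|\,\P(T_u\le b)\ge\|g\|/2 .
\]
The Cauchy--Schwarz inequality gives $\P(T_u\le b,\,Y>0)\ge c(\|g\|\wedge1)$. The difference $\Phi(t+T_u)-\Phi(t+T_{u+z})$ is always nonnegative, and on this event it is at least $e^{-1-b}-e^{-3b}>0$.
\end{proof}

Conversely, the expected discrepancy is carried by events on which one solution is extinct and the other is large. This is the first of two places where we need $\nu<2$.

\begin{lemma}\label{lem:macro}
Let $(u,v)$ be a $\rho$-pair with $\|u_0\|+\|v_0\|=1$. For all $L$ larger than a constant depending only on $\gamma$,
\[
\P\big(\text{one of }u_L,v_L\text{ is zero and the other has mass}\ge1\big)\ge cL^{-1}\big(\delta(\rho)-e^{-L/2}\big).
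\]
\end{lemma}

\begin{proof}
Let $\sigma=T_u\wedge T_v$ and $y=\|u_\sigma\|+\|v_\sigma\|$. We have $|\Phi(T_u)-\Phi(T_v)|\le e^{-\sigma}(1\wedge|T_u-T_v|)$. By \eqref{surv} and $\nu<2$,
\[
\E\big[1\wedge|T_u-T_v|\ \big|\ \cF_\sigma\big]\le1\wedge\Big(Cy\int_0^1t^{-\nu/2}dt\Big)\le C(y\wedge1).
\]
Hence
\begin{equation}\label{ymass}
\delta(\rho)\le C\,\E[y\wedge1;\sigma\le L/2]+e^{-L/2}.
\end{equation}
Now condition on $\cF_\sigma$, on the event $\{\sigma\le L/2\}$, and let $Y=\|u_L\|+\|v_L\|$. Lemma \ref{lem:var} and \eqref{surv} give, for large $L$,
\[
\E Y=y,\qquad\E Y^2\le y^2+CLy,\qquad\P(Y>0)\le y/2 .
\]
Thus $\E[Y;Y\ge1]\ge y/2$, and $\P(Y\ge1)\ge c(y\wedge1)/L$ by the Cauchy--Schwarz inequality. Combine this with \eqref{ymass}.
\end{proof}

\section{Pathwise nonuniqueness}\label{sec:main}

The remaining ingredient says that the edge of the support quickly releases an isolated component at a small scale. It does not depend on any uniqueness assumption. We first use it to prove Theorem \ref{thm:main}, and then prove it in Section \ref{sec:edge}.

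\begin{proposition}\label{prop:edge}
Let $N\ge2$. For every $L\ge L_0(\gamma,N)$ there is a number $\ell\in[L^{-N-2},L^{-N-1}]$ with the following property. If $s$ is conservative and admissible with $\frac12\le\|s_0\|\le2$, then there are a stopping time $\tau\le L^{1-2N}$ and an $\cF_\tau$-measurable point $x$ such that, with probability at least $1/L$,
\begin{equation}\label{cap}
s_\tau=0\text{ on }[x-L\ell,x+L\ell],\qquad\bar s_\tau(x)=\ell^\nu,\qquad\|s_\tau\|\le3 .
\end{equation}
\end{proposition}

\subsection{Proof of pathwise nonuniqueness: Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Suppose that $\cU\ne\{0\}$. Since $\nu<2$, we can fix an integer $N\ge2$ with $N(2-\nu)\ge9$. Define $L=L(\rho)$ by
\begin{equation}\label{defL}
\delta:=\delta(\rho)=L^{4-2N}.
\end{equation}
By Lemma \ref{lem:delta}, $L$ is finite and tends to infinity as $\rho\uparrow1$. We take $L$ large and let $\ell$ be as in Proposition \ref{prop:edge}. No constant below depends on $\rho$ or on the pair.

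Let $(u,v)$ be any $\rho$-pair with $\|u_0\|+\|v_0\|=1$, and put $s=u+v$. For a stopping time $\sigma\le1$, \eqref{markov} gives
\[
\cM(\sigma):=\cV_\sigma(u_\sigma)-\cV_\sigma(v_\sigma)=\E[\Phi(T_u)-\Phi(T_v)\mid\cF_\sigma].
\]
By Lemma \ref{lem:var} and Doob's inequality, there is a constant $t_*\in(0,1]$ such that
\begin{equation}\label{range}
\P\big(\tfrac12\le\|s_t\|\le2\text{ for all }t\le t_*\big)\ge\tfrac34 .
\end{equation}
Put $h=2L^{1-2N}$, $J=\lfloor t_*/h\rfloor$ and $t_j=jh$. For $j<J$, on the event $\{\frac12\le\|s_{t_j}\|\le2\}$, apply Proposition \ref{prop:edge} from time $t_j$. It gives a stopping time $\tau_j\le t_j+h/2$, a point $x_j$, and an event $E_j\in\cF_{\tau_j}$ on which \eqref{cap} holds, with $\P(E_j\mid\cF_{t_j})\ge1/L$. On the complementary event set $\tau_j=t_j$ and regard $E_j$ as not occurring. Let $\sigma_j=\tau_j+L\ell^2\le t_{j+1}$.

\medskip\noindent\emph{Step 1: one component.} We claim that on $E_j$,
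\begin{equation}\label{claim}
\P\big(|\cM(\sigma_j)|\ge c_0\ell^\nu\ \big|\ \cF_{\tau_j}\big)\ge c\,\delta/L .
\end{equation}
Condition on $\cF_{\tau_j}$, and split $u_{\tau_j}$ and $v_{\tau_j}$ into their parts to the left and to the right of $x_j$. By Lemma \ref{lem:U}, all four parts belong to $\cU$.

Let $(\widetilde W,\widetilde W^\perp)$ be an independent copy of $(W,W^\perp)$. From time $\tau_j$, run a $\rho$-pair $(u^-,v^-)$ from the left parts, using $(W,W^\perp)$ on $\{y<x_j\}$ and the copy on $\{y>x_j\}$. Run a $\rho$-pair $(u^+,v^+)$ from the right parts, using the copy on $\{y<x_j\}$ and $(W,W^\perp)$ on $\{y>x_j\}$. The two pairs are independent by (F1).

Let $B$ be the event that one of these four solutions charges the opposite side of $x_j$ by time $\sigma_j$. By \eqref{cap} and \eqref{conf} at scale $\ell$,
\[
\P(B)\le C\ell^{-\nu}e^{-L/4}.
\]
Until the first such crossing, $u^-+u^+$ and $v^-+v^+$ solve \eqref{SHE} with noises $W$ and $W^\rho$. By pathwise uniqueness, $u=u^-+u^+$ and $v=v^-+v^+$ at time $\sigma_j$, off $B$.

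Evaluating all fields at time $\sigma_j$, define
\begin{align*}
\cM^-&=\cV_{\sigma_j}(u^-)-\cV_{\sigma_j}(v^-),& G&=\{\|u^-\|+\|v^-\|\le6\},\\
G_0&=\{u^+=v^+=0\},& G_1&=\{\text{one of }u^+,v^+\text{ is zero, the other has mass}\ge\ell^\nu\}.
\end{align*}
Markov's inequality gives $\P(G)\ge1/2$. At scale $\ell$, the right pair has initial mass $1$ and runs for time $L$. So $\P(G_0)\ge1/2$ by \eqref{surv}, and $\P(G_1)\ge c\delta/L$ by Lemma \ref{lem:macro} and \eqref{defL}.

On $G_0\setminus B$ we have $\cM(\sigma_j)=\cM^-$. On $(G\cap G_1)\setminus B$, Lemmas \ref{lem:U}(i) and \ref{lem:add} give $|\cM(\sigma_j)-\cM^-|\ge2c_0\ell^\nu$. Therefore $|\cM(\sigma_j)|\ge c_0\ell^\nu$, off $B$, on each of the two disjoint events
\[
G\cap\{|\cM^-|\ge c_0\ell^\nu\}\cap G_0\qquad\text{and}\qquad G\cap\{|\cM^-|<c_0\ell^\nu\}\cap G_1 .
\]
Since $(G,\cM^-)$ is independent of $(G_0,G_1)$, the left side of \eqref{claim} is at least
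\[
\tfrac12\min\{\P(G_0),\P(G_1)\}-\P(B).
\]
Now $\delta$ and $\ell$ are bounded below by fixed powers of $L$, while $\P(B)$ decays exponentially in $L$. This proves \eqref{claim} for large $L$.

\medskip\noindent\emph{Step 2: many components.} By Step 1, on $\{\frac12\le\|s_{t_j}\|\le2\}$,
\[
\P\big(|\cM(\sigma_j)|\ge c_0\ell^\nu\ \big|\ \cF_{t_j}\big)\ge p:=c\,\delta L^{-2}.
\]
By \eqref{defL}, $pJ\ge cL$. Successive conditioning and \eqref{range} give
\[
\P\Big(\max_{j<J}|\cM(\sigma_j)|\ge c_0\ell^\nu\Big)\ge\tfrac34-(1-p)^J\ge\tfrac12 .
\]
Doob's inequality for the martingale $(\cM(\sigma_j))_{j<J}$ then yields
\[
\E|\Phi(T_u)-\Phi(T_v)|\ge\tfrac12c_0\ell^\nu .
\]
Taking the infimum over pairs, we obtain
\[
L^{4-2N}=\delta\ge cL^{-(N+2)\nu}\ge cL^{-N\nu-4}.
\]
Hence $L\le L^{N(2-\nu)-8}\le C$, which contradicts $L(\rho)\to\infty$. So $\cU=\{0\}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:edge}}\label{sec:edge}

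The edge of the support may be very steep at the scale we want. We first show that steepness relaxes, and then open a gap. Call $w\in C_c^+$ \emph{$m$-tame at $x$} if
\[
\bar w(x)\ge1\qquad\text{and}\qquad\bar w(y)\le m\,e^{(x-y)_+}\quad\text{for all }y\in\R,
\]
and \emph{$m$-tame} if this holds for some $x$. Let $\omega(y)=1\wedge e^{4y}$, which is a weight.

\begin{lemma}\label{lem:relax}
There is $C_1\ge e$ with the following property. Let $s$ be conservative and admissible, let $s_0$ be $m$-tame with $m\ge e$, and put $T=\log m$. Then $y\mapsto4^as(T,y/4)$ is $C_1T$-tame with probability at least $1/(C_1T)$.
\end{lemma}

\begin{proof}
Let $s_0$ be $m$-tame at $x$. By Lemma \ref{lem:var},
\[
\mu(y):=\E\,\bar s_T(y)=\E\,\bar s_0(y+\sqrt T\xi),
\]
where $\xi$ is standard normal. The function $\mu$ is continuous, tends to $0$ at $+\infty$, and satisfies $\mu(x)\ge1/2$. After a translation we may assume that $\mu(0)=1/2$ and $x\le0$. Then $\bar s_0(-z)\le me^z$ for $z\ge0$.

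For $d\ge0$ we have $\mu(-d)=\E\,\bar s_0(-Z)$, where $Z$ is normal with mean $d$ and variance $T$. On $(-\infty,3T]$, the density of $Z$ is at most $e^{3d}$ times the centered one. Hence
\[
\mu(-d)\le e^{3d}\mu(0)+m\,\E[e^Z;Z>3T]\le\tfrac12e^{3d}+e^{T-6T}\,\E e^{3Z}\le2e^{3d}.
\]
It follows that
\begin{equation}\label{eight}
(s_0,S_T\omega)=\E(s_T,\omega)=\int_0^\infty4e^{-4r}\mu(-r)\,dr\le8 .
\end{equation}
Let $\chi=\1_{[0,\infty)}$. For integers $0\le j<T$ and $t\in[j,(j+1)\wedge T]$ we have $(S_{T-t}\chi)^2\le S_{T-t}\omega\le CS_{T-j}\omega$. Apply \eqref{var} on each of these intervals and use \eqref{eight}:
\[
\operatorname{Var}\bar s_T(0)=\E\int_0^T\big(q_t,(S_{T-t}\chi)^2\big)\,dt\le C\sum_{j<T}\E(s_j,S_{T-j}\omega)\le CT .
\]
The Paley--Zygmund inequality gives $\P(\bar s_T(0)\ge1/4)\ge c/T$. By \eqref{eight} and Markov's inequality, with probability at least $c/(2T)$ we have both $\bar s_T(0)\ge1/4$ and $(s_T,\omega)\le CT$. The second bound implies $\bar s_T(y)\le CT/\omega(y)$. The rescaling multiplies masses by $4^\nu\in[4,16]$ and replaces $\omega(y)$ by $1\wedge e^y$, which gives the claim.
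\end{proof}

Fix $m_*\ge e$ such that $C_1\log m\le\sqrt m$ for all $m\ge m_*$.

\begin{lemma}\label{lem:gap}
There are constants $c_1,t_1>0$ with the following property. Let $s$ be conservative and admissible, and let $s_0$ be $m_*$-tame at $0$. For every $\theta\in(0,1/2]$, with probability at least $c_1$ there is a time $t\le t_1$ at which $s_t=0$ on $[-5,-3]$ and $\bar s_t(-4)=\theta$.
\end{lemma}

\begin{proof}
Let $I=[-5,-3]$, and choose $\phi$ supported in $[-7,-1]$ and equal to $1$ on $[-6,-2]$. We work under the measure $\P_\lambda$ of Lemma \ref{lem:clear}, and choose $t_0$, $t_1$ and $\lambda$ in that order. Tameness gives $(s_0,\omega)\le C$.

Choose a smooth $\chi$ with $\1_{[0,\infty)}\le\chi\le\1_{[-1,\infty)}$. Then $(s_0,\chi)\ge1$ and $(k,\chi)=0$. For $t_0\le1$, \eqref{mean} and \eqref{var} give
\[
\E_\lambda\int_0^{t_0}(s,|\chi''|)\,dt\le Ct_0,\qquad\E_\lambda\langle M(\chi)\rangle_{t_0}\le Ct_0^{\nu/2},
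\]
uniformly in $\lambda$ and $t_1$. So we can fix $t_0$ such that
\[
\P_\lambda\big(\bar s_{t_0}(-4)<1/2\big)\le1/6 .
\]

Let $\sigma'=\inf\{t\ge t_0:s_t\not\equiv0\text{ on }I\}$. On $\{\sigma'>t_0\}$, the field $s\1_{\{y>-4\}}$ is admissible from time $t_0$ up to $\sigma'$. Its expected mass at time $t_0$ is at most $C$, by \eqref{mean}. By \eqref{surv}, we can fix $t_1>t_0$ such that, for all $\lambda$,
\[
\P_\lambda\big(\bar s_{t_1}(-4)>0,\ \sigma'\ge t_1\big)\le1/6 .
\]
Finally, by Lemma \ref{lem:clear}, fix $\lambda$ such that $\P_\lambda(s\not\equiv0\text{ on }[t_0,t_1]\times I)\le1/6$.

With $\P_\lambda$-probability at least $1/2$, the field $s$ vanishes on $[t_0,t_1]\times I$ while the continuous function $t\mapsto\bar s_t(-4)$ falls from at least $1/2$ to $0$. It must then pass through $\theta$. By \eqref{gir}, we can take $c_1=e^{-\lambda^2}/4$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:edge}]
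Let $r=L^{-N}$ and $m_0=2L^{2N}$. The initial mass of $s^{(r)}$ lies in $[1,m_0]$. So its initial value is $m_0$-tame at any point to the left of its support.

Put $m_{i+1}=C_1\log m_i$, and let $n$ be the first index with $m_n\le m_*$. Since $m_{i+1}\le\sqrt{m_i}$ for $i<n$, we have, for large $L$,
\[
\prod_{i=1}^nm_i\le m_1^2,\qquad4^n\le16(\log m_1)^2\le L .
\]
Apply Lemma \ref{lem:relax} $n$ times, restarting and dividing the scale by $4$ each time. This takes a deterministic time, at most $2r^2\log m_0$ in the original units. With probability at least $m_1^{-2}$, the state then reached is $m_*$-tame at the scale $r_*=4^{-n}r$. Choose a point of tameness measurably.

Apply Lemma \ref{lem:gap} at scale $r_*$ with $\theta=L^{-\nu}$. Let $\tau$ be the first time at which its conclusion holds, truncated at $L^{1-2N}$, and let $x$ be the midpoint of the resulting gap. If the state reached was not tame, set $\tau=L^{1-2N}$ and $x=0$. Put
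\[
\ell=r_*/L\in[L^{-N-2},L^{-N-1}].
\]
For large $L$ we have $r^2(2\log m_0+t_1)<L^{1-2N}$ and $c_1m_1^{-2}\ge2/L$. Hence, with probability at least $2/L$, the field $s_\tau$ vanishes on $[x-L\ell,x+L\ell]$ and $\bar s_\tau(x)=\theta r_*^\nu=\ell^\nu$.

Finally, Lemma \ref{lem:var} and Doob's inequality give $\P(\|s_\tau\|>3)\le CL^{(1-2N)\nu/2}\le1/L$ for large $L$. This proves \eqref{cap}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, Noise sensitivity of Boolean functions and applications to percolation, \emph{Publ. Math. IH\'ES} 90 (1999).
\bibitem{BMP} K. Burdzy, C. Mueller and E. Perkins, Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations, \emph{Illinois J. Math.} 54 (2010).
\bibitem{Chen} Y.-T. Chen, Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration, \emph{Ann. Probab.} 43 (2015).
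\bibitem{HKY} B.-S. Han, K. Kim and J. Yi, On the support of solutions to nonlinear stochastic heat equations, arXiv preprint, July 2024.
\bibitem{HKY2} B.-S. Han, K. Kim and J. Yi, Instantaneous shrinking of supports for stochastic PDEs, arXiv:2609.01984.
\bibitem{HP} T. Hughes and E. Perkins, On the boundary of the zero set of super-Brownian motion and its local time, arXiv:1802.03681.
\bibitem{Kechris} A. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.
\bibitem{KS} N. Konno and T. Shiga, Stochastic partial differential equations for some measure-valued diffusions, \emph{Probab. Theory Related Fields} 79 (1988).
\bibitem{Krylov} N. V. Krylov, On a result of C. Mueller and E. Perkins, \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem{Kurtz} T. Kurtz, The Yamada--Watanabe--Engelbert theorem for general stochastic equations and inequalities, \emph{Electron. J. Probab.} 12 (2007).
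\bibitem{LJR} Y. Le Jan and O. Raimond, Flows, coalescence and noise, \emph{Ann. Probab.} 32 (2004).
\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang, Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient, arXiv:2611.26544.
\bibitem{MMP14} C. Mueller, L. Mytnik and E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients, \emph{Ann. Probab.} 42 (2014).
\bibitem{MMP17} C. Mueller, L. Mytnik and E. Perkins, On the boundary of the support of super-Brownian motion, \emph{Ann. Probab.} 45 (2017).
\bibitem{MT} C. Mueller and R. Tribe, A phase transition for a stochastic PDE related to the contact process, \emph{Probab. Theory Related Fields} 100 (1994).
\bibitem{MP} L. Mytnik and E. Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case, \emph{Probab. Theory Related Fields} 149 (2011).
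\bibitem{SBM} \emph{Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion}, arXiv:2612.17220.
\bibitem{Reimers} M. Reimers, One dimensional stochastic partial differential equations and the branching measure diffusion, \emph{Probab. Theory Related Fields} 81 (1989).
\bibitem{Shiga} T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, \emph{Canad. J. Math.} 46 (1994).
\bibitem{SV} D. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.
\end{thebibliography}

\end{document}
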